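# Distances on random translation surfaces of large genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the distance between two uniform points of a unit-area translation surface of genus $g$, drawn from the Masur–Veech measure. We prove that $\sqrt{8\pi g}$ times this distance, centered by $\log g$, converges in distribution, and we identify the limit. The number of straight segments on the shortest path satisfies a central limit theorem with mean $\frac12\log g$ and variance $\frac14\log g$. The proof compares the surface with a configuration model of rectangles, and analyzes that model by the method of Bhamidi, van der Hofstad and Hooghiemstra for first passage percolation on random graphs.

## 1. Introduction

A translation surface is a closed surface obtained by gluing Euclidean polygons by translations. The unit-area surfaces of genus $g$ carry a natural probability measure, due to Masur [11] and Veech [15]. Much has been learned about this measure as $g\to\infty$, including its normalization [2, 8], the shortest saddle connections [13] and the neighborhood of a typical point [6].

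We address a global question: how far apart are two typical points? Masur, Rafi and Randecker [12] observe that Mirzakhani's work on hyperbolic surfaces [14] suggests the scale $\log g/\sqrt g$ for the diameter. Their own results show that this guess fails for surfaces with a single cone point. For a generic surface we prove the following.

> *Two typical points are at distance $(\log g+O(1))/\sqrt{8\pi g}$, and the shortest path between them passes through about $\frac12\log g$ cone points.*

The guiding idea comes from Bhamidi, van der Hofstad and Hooghiemstra [4]. They grow shortest-weight clusters from two vertices of a random graph, and pair each stub only when a cluster reaches it. The clusters are then close to independent branching processes, and the unpaired stubs determine how they connect.

Two obstacles arise on a surface. The Masur–Veech measure has no evident stubs, so we must find a configuration model inside it. That model describes only most of the surface, so we must also show that the remainder provides no shortcuts.

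## 2. Notation and definitions

A cone point of angle $2\pi(k+1)$ is a *zero* of order $k$. Let $\mathcal H(\kappa)$ be the stratum of surfaces with labeled zeros of orders $\kappa=(\kappa_1,\kappa_2,\ldots)$. Let $\nu$ be Lebesgue measure in period coordinates, normalized by the integer lattice. It is invariant under $\mathrm{SL}_2(\mathbb R)$. Aggarwal's volume theorem [2] is equivalent to
$$
\mathcal Z(\kappa):=\int_{\mathcal H(\kappa)}e^{-\mathrm{Area}}\,d\nu=\bigl(2+O(1/g)\bigr)\frac{\bigl(\sum_i(\kappa_i+1)\bigr)!}{\prod_i(\kappa_i+1)},\tag{2.1}
$$
uniformly in $\kappa$. This remains true with one marked point, regarded as a zero of order $0$, since marking a point multiplies $\mathcal Z$ by the mean area.

A generic surface has $n=2g-2$ simple zeros. Let $X$ have law $e^{-\mathrm{Area}}d\nu/\mathcal Z(1^n)$. Its area $A$ has the Gamma$(2n+1)$ distribution, and rescaling $X$ to unit area gives the Masur–Veech law.

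A geodesic consists of straight segments that meet at zeros with angles at least $\pi$ on both sides. The displacement vectors of these segments are its *steps*, and their number is its *hopcount*. Each homotopy class with fixed endpoints contains exactly one geodesic.

Put $\lambda=\sqrt{2\pi}$. Then
$$
\mathrm{Leb}\Bigl\{(w_1,\ldots,w_k)\in(\mathbb R^2)^k:\sum_i|w_i|\le s\Bigr\}=\frac{(\lambda s)^{2k}}{(2k)!}.\tag{2.2}
$$
Let $\mathcal B$ be the branching process in which the steps from an individual to its children form a unit Poisson process in $\mathbb R^2$. Write $|v|$ for the generation of $v$, and $T_v$ for the total length of its steps. The martingale $W^{(k)}=\sum_{|v|=k}e^{-\lambda T_v}$ is bounded in $L^2$, because $\mathbb E\sum_{|v|=k}e^{-2\lambda T_v}=4^{-k}$. Its limit $W$ has mean one and is almost surely positive. Summing over last common ancestors also gives
$$
\bigl\|\#\{v:T_v\le s\}\bigr\|_2\le Ce^{\lambda s}.\tag{2.3}
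$$

The letters $C,c$ denote positive constants, and w.h.p. means with probability tending to one.

## 3. Results

### 3.1. Shortest paths between typical points

Choose two independent uniform points on a unit-area Masur–Veech surface of genus $g$. Let $D_g$ be their distance, and let $H_g$ be the hopcount of a measurably chosen shortest path between them.

**Theorem 3.1 (Hopcount and distance).** *As $g\to\infty$, the following hold jointly.*

*(a) The hopcount satisfies*
$$
\frac{H_g-\frac12\log g}{\sqrt{\frac14\log g}}\xrightarrow{d}Z.
$$

*(b) The distance satisfies*
$$
\sqrt{8\pi g}\,D_g-\log(8g)\xrightarrow{d}\log E-\log W_1-\log W_2.
$$

*Here $Z,E,W_1,W_2$ are independent, $Z$ is standard normal, $E$ is exponential with mean one, and $W_1,W_2$ are copies of $W$.*

### 3.2. Discussion and related literature

*Earlier bounds.* In [12] the expected covering radius is shown to be $O(\sqrt{\log g/g})$. The work closest to ours is the announcement of Bowen, Rafi and Vallejos [6]. They identify the local limit, the Poisson translation plane, whose zeros form the process $\mathcal B$ after scaling. They also bound the probability that two given zeros are within distance $r$ by $Cg^{-1}e^{4r\sqrt{\pi g}}$. This gives the lower bound $\log g/\sqrt{16\pi g}$ for typical distances, which is too small by a factor $\sqrt2$. We know of no published upper bound of the correct order.

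*First passage percolation.* The limit in (b) has the form found in [4]. The constants in (a) are those of the complete graph with edge weights $E^{1/2}$ [3]. The description of competing paths by a Poisson process with random intensity follows [5].

*Other borrowed tools.* We use Veech's rectangles [15] and the collapse of saddle connections of Eskin, Masur and Zorich [9]. The idea of composing many such surgeries appears in [6].

*The diameter.* The theorem shows that w.h.p. the diameter is at least $(1-o(1))\log g/\sqrt{8\pi g}$. We expect this to be sharp, but we do not prove an upper bound for the diameter.

## 4. Overview of the proof and organization of the paper

We state three propositions and deduce the theorem from them. They are proved in Sections 5–7. We use the scales
$$
\rho=c_1\log\log n,\qquad \ell=(\log n)^{c_2},\qquad\theta=\ell^{-10},\qquad\delta\asymp\theta^{c_3},\qquad\eta=\delta^{1/9}.\tag{4.1}
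$$
Here $\delta$ is a power of two, and $c_1,c_2,c_3$ are large constants chosen in that order. The constants $C$ do not depend on them. For fixed $u\in\mathbb R$, put $t=t(u)=(\log 4n+u)/\lambda$.

### 4.1. A configuration model of rectangles

Let $I$ be a horizontal segment of length $L$ in $X$, running from a uniform point $o$ to a point $o'$. From every zero, and from $o$ and $o'$, draw all vertical rays until they meet $I$. We call these *prongs*. For almost every $(X,o,L)$ they cut $X\setminus I$ into $2n+3$ rectangles.

A zero has four prongs, alternately downward and upward, of lengths $a_1,b_1,a_2,b_2$. Two consecutive prongs form a *stub* of height $a_i+b_j$. It faces left if $i=j$ and right otherwise. Each end of $I$ has two prongs $a,b$ and three stubs, of heights $a+b$, $a$ and $b$. Every rectangle joins a right-facing stub to a left-facing stub of the same height.

**Construction 4.1 (The configuration surface).** Given $m>0$ and $q\in(0,1)$, put $p_i=(1-q)q^i$ for $i\ge0$.

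1. For every type $\tau=(i_1,j_1,i_2,j_2)$, take $\lfloor np_\tau\rfloor$ zeros, where $p_\tau=p_{i_1}p_{j_1}p_{i_2}p_{j_2}$.
2. Give each zero an independent uniform *offset* $U\in[0,1]$, and prongs $a_k=m(i_k+U)$ and $b_k=m(j_k+1-U)$. A stub with indices $i,j$ has *size* $d=i+j+1$ and height $md$.
3. For each size, pair the left-facing and right-facing stubs uniformly. Their numbers agree by symmetry.
4. Join each pair by a rectangle whose area is an independent exponential variable of mean one.

The result $X^*$ is a flat surface with horizontal boundary. Our parameters will satisfy
$$
\delta^C\le1-q\le C\delta,\qquad \ell\le m/(1-q)\le2\ell.\tag{4.2}
$$

**Proposition 4.2 (Comparison of the two surfaces).** *One can choose $L$, and couple $X$ with a configuration surface having random parameters that satisfy (4.2), so that w.h.p. all but $\eta n$ rectangles of each surface are* matched. *A matched rectangle joins the same stubs and has the same area in both surfaces, and the prongs at its ends differ by at most $2m$.*

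### 4.2. Geodesics in the configuration surface

A rectangle of $X^*$ is *admissible* if its area lies in $[\theta,\log^2n]$ and every index $i$ of its two zeros satisfies $\theta\le mi\le\ell\sqrt{\log n}$. Its width is then at least $\theta^2$. A curve is admissible if it uses only such rectangles.

The *itinerary* of a geodesic is its sequence of rectangles, which is a non-backtracking path in the underlying graph. The geodesic is the shortest curve with this itinerary and the given endpoints. An admissible geodesic of length at most $\log n$ uses at most $\theta^{-3}$ rectangles.

An admissible geodesic is *robust* if:

- every step has horizontal extent at least $\theta$;
- the directions of consecutive steps differ by at least $\theta$;
- whenever it crosses the interior of a prong, it does so at distance at least $\theta$ from both ends.

Let $x^*,y^*$ be independent uniform points of $X^*$. Let $\Gamma(u)$ be the set of admissible geodesics between them of length at most $t(u)$. The *mark* of a geodesic of length $s$ and hopcount $k$ is
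$$
\Bigl(\lambda s-\log4n,\ \ (k-\tfrac12\log n)\big/\sqrt{\tfrac14\log n}\Bigr).
$$
Let $\Lambda$ be the product of $e^sds$ and the standard normal law.

**Proposition 4.3 (Short geodesics in $X^*$).** *The following hold for every sequence of parameters satisfying (4.2). Let $\mathcal D$ be any random set of at most $\eta n$ rectangles, chosen before $x^*$ and $y^*$.*

*(a) The marks of $\Gamma(u)$ converge in distribution to a Poisson process on $(-\infty,u]\times\mathbb R$ with random intensity $W_1W_2\Lambda$. W.h.p. every element of $\Gamma(u)$ is robust.*

*(b) W.h.p. no element of $\Gamma(u)$ uses a rectangle of $\mathcal D$.*

*(c) W.h.p. all but $n\ell^{-1/2}$ zeros are* safe, *meaning that their ball of radius $\rho+1$ avoids $\mathcal D$, the inadmissible rectangles and the boundary.*

### 4.3. Volume growth in the original surface

The next bounds hold for $X$ itself and rule out shortcuts. Write $|B(\sigma,s)|$ for the area of a ball, and let $x,y$ be independent uniform points of $X$.

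**Proposition 4.4 (Balls and long steps).**

*(a) For $s\le\log n$, with the sum taken over all zeros,*
$$
\mathbb E\sum_\sigma|B(\sigma,s)|^4\le n(\log n)^Ce^{4\lambda s}.
$$

*(b) The probability that the shortest path from $x$ to $y$ has length at most $t$ and has a step longer than $\rho$ is at most $(\log n)^Ce^{-\lambda\rho}$.*

### 4.4. The completion of the proof

Use the coupling of Proposition 4.2, and let $\mathcal D$ be the set of unmatched rectangles. The matched rectangles carry a proportion $1-o(1)$ of both areas. We may therefore assume that w.h.p. $x^*,y^*$ are the affine images of $x,y$.

On matched admissible rectangles, all widths and prong lengths agree up to $\theta^{-C}\delta$. Take a robust geodesic in $\Gamma(u+1)$ that uses only these rectangles, and join the same zeros by straight segments in $X$. There are at most $\theta^{-3}$ rectangles, and all slopes are at most $\theta^{-2}$. Hence crossing points, angles and length change by at most $\theta^{-C}\delta=o(\theta)$. By robustness the new path is a geodesic of $X$, with the same itinerary and hopcount. We call it the *counterpart*. By Proposition 4.3(a) and (b), w.h.p. every element of $\Gamma(u+1)$ has one.

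Conversely, suppose that the shortest path $\gamma$ from $x$ to $y$ has length at most $t$. Let $\Sigma$ be the set of zeros of $X$ that do not correspond to safe zeros. W.h.p. $|\Sigma|\le2n\ell^{-1/2}$ and $A\ge n$. On this event, the conditional probability that $\gamma$ has length at most $t$ and visits $\Sigma$ is at most
$$
n^{-2}\sum_{s=0}^{\lfloor t\rfloor}\sum_{\sigma\in\Sigma}|B(\sigma,s+1)|\,|B(\sigma,t-s)|.
$$
Apply Hölder's inequality with exponents $2,4,4$, and then Proposition 4.4(a). The expectation of this sum on the same event is at most $(\log n)^C\ell^{-1/4}=o(1)$.

By Proposition 4.4(b), we may also assume that all steps of $\gamma$ are shorter than $\rho$. W.h.p. there is more than one step, so every step has a safe zero at one end. If a step crossed $I$ or left the matched admissible rectangles, we could copy it to $X^*$ from that zero up to its first exit. The copy would have length at most $\rho+o(1)$, contradicting safety.

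Thus $\gamma$ can be copied to $X^*$ with an error $o(1)$ in length. The geodesic of $X^*$ with this itinerary belongs to $\Gamma(u+1)$, and its counterpart is $\gamma$ by uniqueness of geodesics.

The limiting process in Proposition 4.3(a) has distinct first coordinates. Letting $u\to\infty$, we conclude that the mark of $\gamma$ converges to the leftmost point of that process. This point is distributed as $(\log E-\log W_1W_2,\,Z)$. Finally,
$$
\lambda|\gamma|=\sqrt{2\pi A}\,D_g,\qquad A=4g+O_{\mathbb P}(\sqrt g),\qquad 4n\sim8g,
$$
which proves Theorem 3.1. ∎

## 5. Proof of Proposition 4.2

We first prove a version in which the scale of the prongs is not prescribed.

**Lemma 5.1 (Comparison at an unspecified scale).** *Let $\delta$ be a power of two, with $1/\delta$ between $\log n$ and a fixed power of $\log n$. Suppose that $L$ has conditional density at most one given $(X,o)$, and that $L\le e^{\delta n}$ w.h.p. Then:*

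*(a) w.h.p. the ratio of any two prong lengths is at most $e^{C\delta n}$;*

*(b) the coupling of Proposition 4.2 exists, with parameters satisfying the first condition of (4.2).*

In its proof we work on the event $\{A\ge n,\ L\le e^{\delta n}\}$.

### 5.1. The law of the rectangles

Form the *prong graph*, whose nodes are the rectangles. Each prong $\alpha$ is an edge, directed from the rectangle on its left to the rectangle on its right. The prong lengths $f=(f_\alpha)$ form a circulation on this graph. Let $df$ be Lebesgue measure in the coordinates outside a spanning tree. It does not depend on the tree.

Listing the rectangles along each side of $I$ shows that the prong graph is the union of two edge-disjoint Hamilton paths. Their four *end rectangles* are those attached to the stubs with a single prong.

Let $G$ be the pairing of stubs, where the two ways of numbering the prongs at each zero are chosen with equal probability. Write $h_e$ and $\omega_e$ for the height and area of a rectangle $e$.

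The widths and the coordinates of $f$ are $4n+5$ real numbers. Together with $G$ they determine $(X,o,L)$. Locally they are integer linear functions of the $4n+5$ real coordinates of $(X,o,L)$, so the Jacobian is at least one in absolute value. By (2.1), the law of $(G,f,\omega)$ is therefore bounded by
$$
\frac1{(2n)!}\,df\,\prod_e\frac{e^{-\omega_e}\,d\omega_e}{h_e}.\tag{5.1}
$$

### 5.2. Rounding the prongs

We do not yet know that the prongs have comparable lengths, so the mesh must depend on the scale.

The *level* of a length $a$ is $\lfloor\log_2a\rfloor$. Fix a small absolute constant $\zeta$. A level is *crowded* if at least $\zeta n$ rectangles have their height at that level. Put $R=30\log_2(1/\delta)$, and let $\mathcal U$ be the set of levels within $R$ of a crowded one. The *mesh* at level $k$ is
$$
\delta\,2^{\,k-|\mathcal U\cap(-\infty,k]|}.
$$
It is constant on each interval of $\mathcal U$, doubles at every other level, and lies between $\delta^C2^k$ and $\delta2^k$. Let $m_\alpha$ and $m_e$ be the meshes of $f_\alpha$ and $h_e$.

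For each mesh $m$, keep only the prongs of that mesh, and identify all nodes that have a prong of another mesh. Then $f/m$ is a circulation on the resulting graph. By the integrality theorem for flows, its entries can be rounded up or down to an integer circulation $z$. Which roundings work depends only on the fractional parts of $f/m$. We take the first in a fixed order.

A zero is *regular* if the levels of its four prongs are within $R/2$ of one crowded level. All other vertices, including $o$ and $o'$, are *irregular*.

The *class* of a rectangle is $c=(m_e,d)$. Here $d=z_\alpha+z_\beta+1$ if the rectangle has a stub $(\alpha,\beta)$ at a regular zero, and $d=\lceil h_e/m_e\rceil$ otherwise. If both ends are regular, all four prongs have mesh $m_e$, so the two values of $d$ agree. Put $m_c=m_e$ and $h_c=m_ed=h_e+O(m_e)$.

The *type* of a regular zero consists of its mesh and its four integers. The type of an irregular vertex consists of the levels and integers of its prongs and the classes of its stubs. The *code* $\xi$ consists of all types, the crowded levels, and the difference $K$ between the largest and smallest level of a prong.

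Let $\iota$ be the absolute difference between the levels of the prongs of a stub, with $\iota=0$ for a single prong. Give a type the weight
$$
w(\tau)=\prod_{\text{prongs}}m_\alpha\prod_{\text{stubs}}(m_ch_c)^{-1/2},
$$
multiplied by $\prod_{\text{stubs}}2^{(\iota+2)/3}$ if it is irregular. Let $k_o$ be the level of the longer prong of $o$.

**Lemma 5.2 (The probability of a code).** *Replace the areas of the end rectangles by independent exponential variables. Then the law of $(\xi,G,\omega)$ is bounded by*
$$
\frac{e^{C\delta n}}{(2n)!}\,2^{-K/12-|k_o|/6}\prod_{\text{zeros }v}w(\tau_v)\prod_ee^{-\omega_e}d\omega_e.\tag{5.2}
$$

*Proof.* Fix $\xi$ and $G$. Let $T$ be a spanning tree of the prong graph that maximizes the product of the meshes. A prong of $T$ with mesh $m$ is then an integer combination of prongs outside $T$ with mesh at most $m$.

Suppose that two circulations with code $\xi$ are congruent modulo $m_\alpha$ at every $\alpha\notin T$. If they agree at all meshes below $m$, they are congruent at every prong of mesh $m$. Their rounding errors there are equal, and so are their integers $z$. By induction on $m$ they coincide. Hence the circulations with code $\xi$ have measure at most $\prod_{\alpha\notin T}m_\alpha$.

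Let $\chi_m$ be the number of components of the subgraph formed by the nodes and prongs of mesh at least $m$. The tree $T$ restricts to a spanning tree of each component, so
$$
\frac{\prod_em_e}{\prod_{\alpha\in T}m_\alpha}=m_{\min}\prod_{m>m_{\min}}2^{\chi_m}.
$$
Consider the first and last visit of each Hamilton path to a component. Each occurs at an end of the path or next to a prong of smaller mesh. Thus $4\chi_m$ is at most the number of incidences with $m_\alpha<m\le m_e$, plus the number of ends with $m_e\ge m$.

Summed over $m$, an irregular stub gives at most $\iota+2$ such incidences, and a regular stub gives none. Therefore
$$
\frac{\prod_em_e}{\prod_{\alpha\in T}m_\alpha}\le\prod_{\text{ends}}m_e^{1/4}\prod_{\text{irregular stubs}}2^{(\iota+2)/4}.
$$
By connectivity, $K\le|\mathcal U|+\sum_{\text{irregular stubs}}(\iota+2)$. Raising the exponent $(\iota+2)/4$ to $(\iota+2)/3$ therefore yields the factor $2^{-K/12}$. Replacing $h_e$ by $h_c$ in (5.1) costs $e^{C\delta n}$.

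It remains to bound the factor of an end of $I$, with prongs $a\ge b$. Including the terms $m_e^{1/4}$, it is at most $Ca^{-5/12}b^{-1/12}$. Every width is at most $L$, so for its two end rectangles we may multiply by $(Lh_e/\omega_e)^\beta\ge1$. Take $\beta=1/3$ if $a<1$, and $\beta=1/12$ otherwise. The resulting powers of $\omega_e$ are integrable. After integrating out these areas, the factor is at most $e^{C\delta n}\min(a^{1/6},a^{-1/3})$. ∎

### 5.3. Summing over codes

Let $N_c$ be the number of rectangles of class $c$. A code allows at most $\prod_cN_c!$ pairings. Write $\mathsf q(\xi)$ for the total mass of (5.2) over all of them.

Fix $K$, $k_o$, the crowded levels and $(N_c)$. There are at most $M=(K+1)\delta^{-C}$ possible classes. Call $c$ *heavy* if $N_c\ge n^{1/10}$. Put $x_c=N_c$ for heavy classes and $x_c=n^{1/5}$ for the others, and define
$$
Q(x)=\sum_{\text{types of zeros}}w(\tau)\prod_{\text{stubs}}\sqrt{x_c}.
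$$
Each rectangle has two stubs, so these codes satisfy
$$
\sum_\xi\mathsf q(\xi)\le e^{C\delta n}\,2^{-K/12-|k_o|/6}\,M^C\,\frac{Q(x)^n}{(2n)!}\prod_c\frac{N_c!}{x_c^{N_c}}.\tag{5.3}
$$
There are at most $3n^{9/10}$ heavy classes. Use Stirling's formula for these, and a geometric series for each other class. This gives
$$
\sum_{(N_c)}\prod_c\frac{N_c!}{x_c^{N_c}}\le e^{-2n}(Mn)^{Cn^{9/10}}e^{CMn^{-1/10}}\le e^{-2n+\delta n}\,2^{K/100}.\tag{5.4}
$$

Put $\phi_c=N_c/(2n+3)$ for heavy $c$, and $\phi_c=0$ otherwise. For each mesh, form the Hankel matrix
$$
\mathsf H_m(i,j)=\sqrt{\phi_{(m,\,i+j+1)}/(i+j+1)},\qquad i,j\ge0.
$$
The squared Hilbert–Schmidt norms of these matrices sum to at most one. The regular types contribute at most
$$
\sum_m\operatorname{Tr}\mathsf H_m^4=:1-\Delta
$$
to $Q(\phi)$, and $\Delta\ge0$.

**Lemma 5.3 (Geometric prongs are optimal).** *We have*
$$
Q(x)\le(2n+3)^2\bigl(1-\Delta/2+C\delta+Kn^{-3/2}\bigr).
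$$
*Moreover, there are $m$ and $q$ with the following property. The terms of $Q(x)/(2n+3)^2$ exceed the law $(p_\tau)$, placed on the types of mesh $m$, by a total mass of at most $C\sqrt\Delta+C\delta+Kn^{-3/2}$.*

*Proof.* Among the singular values of all the $\mathsf H_m$, the largest has square at least $1-\Delta$. The squares of the others sum to at most $\Delta$. Let $m$ be the mesh at which the largest occurs.

The Adamjan–Arov–Krein theorem [1] says that a compact Hankel operator can be approximated in operator norm, to within its second singular value, by a Hankel operator of rank at most one. Such an operator has entries $c\,z^{i+j}$ with $|z|<1$. Its difference from the leading singular term of $\mathsf H_m$ has rank at most two and operator norm at most $2\sqrt\Delta$. Taking absolute values of the entries and normalizing, we find $q$ with
$$
\bigl\|\mathsf H_m-(\sqrt{p_ip_j})\bigr\|_{\rm HS}\le C\sqrt\Delta.\tag{5.5}
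$$
This proves the second assertion for the regular terms of $Q(\phi)$.

If $\Delta$ is below a small absolute constant, (5.5) implies that some crowded level lies within $O(1)$ of the level of $m/(1-q)$. The tails of a sum of two geometric variables then give
$$
\sum\{\phi_c:\ \text{the level of }h_c\text{ is at least }R/4\text{ from every crowded level}\}\le C\Delta+C\delta.\tag{5.6}
$$
For larger $\Delta$, (5.6) is trivial.

Now fix the levels of the four prongs of a zero. The sum over their integers is the trace of a product of four matrices, one for each stub. Consider a stub with levels $k\ge k'$ and meshes $m_1,m_2$. Each pair of integers allows $O(1)$ classes, and each class allows $O(2^{k'}/m_2)$ pairs. The matrix with entries $\sqrt{m_1m_2}\sum_c\sqrt{x_c/(m_ch_c)}$ therefore has Hilbert–Schmidt norm at most $C2^{-\iota/2}y_k$. Here $y_k^2$ is the sum of $x_c$ over the classes within three levels of $k$. These four levels thus contribute at most
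$$
C\prod_{\text{stubs}}2^{-\iota/6}\,y_k\tag{5.7}
$$
to $Q(x)$. The same bound holds with a different vector in place of $x$ at each stub. The constants in (5.6) and (5.7) do not depend on $\zeta$.

Apply (5.7) to the irregular terms of $Q(\phi)$. Those whose levels span at least $R/8$ contribute at most $CR^22^{-R/24}\le C\delta$. The others involve only classes counted in (5.6), for which $y_k^2\le C\zeta$. They contribute at most $C\sum_ky_k^4\le C\zeta(\Delta+\delta)$. Choose $\zeta$ so that $C\zeta\le1/2$.

Finally, by (5.7), the terms of $Q(x)$ with a class that is not heavy contribute at most
$$
\delta^{-C}n^{1/10}\sum_ky_k^3\le\delta^{-C}\bigl(n^{8/5}+Kn^{2/5}\bigr).
$$
Both assertions follow. ∎

### 5.4. The coupling

*Proof of Lemma 5.1.* By (5.3), (5.4) and Lemma 5.3, the codes with a given $K$ and with $\Delta\ge\Delta_0$ have total $\mathsf q$-mass at most
$$
\exp(C\delta n-cK-\Delta_0n/2).
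$$
Hence $\sum_\xi\mathsf q(\xi)\le e^{C\delta n}$, and w.h.p. $K\le C\delta n$ and $\Delta\le\sqrt\delta$. This proves (a).

For these codes, let $S$ be a set of types, and multiply each term of $Q$ by $\exp\{\delta^{1/8}(\mathbf 1_S-p(S))\}$. By Lemma 5.3, the normalized sum is at most $1+C\delta^{1/4}$. Repeat the summation with these weights. Except with probability $e^{-\delta^{1/4}n}$, the proportion of zeros with type in $S$ is at most $p(S)+C\delta^{1/8}$.

It suffices to consider the sets $S$ that contain all types other than the regular types of mesh $m$. There are at most $2^{\delta^{-C}}$ of these. So w.h.p. the empirical law of the types is within $C\delta^{1/8}$ of $(p_\tau)$ in total variation. The bounds on the mesh then give $\delta^C\le1-q\le C\delta$.

Given $\xi$, compare $(G,\omega)$ with uniform pairings within classes and independent exponential areas. By (5.2) and Jensen's inequality, the mean relative entropy is at most $C\delta n$.

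Marton's inequality [10] states that a law with relative entropy $H$ with respect to a product of $N$ laws can be coupled to that product so that, on average, at most $\sqrt{NH/2}$ coordinates differ. A uniform permutation is a product of independent transpositions, and changing one of them changes at most three values. We can therefore couple the two pairings so that, on average, $C\sqrt\delta\,n$ rectangles differ.

Next add and delete $C\delta^{1/8}n$ zeros to obtain the type counts $\lfloor np_\tau\rfloor$. Uniform pairings of two sets of stubs that differ in $j$ elements can be coupled to differ in $O(j)$ pairs. Adding independent offsets gives $X^*$, and Markov's inequality proves (b). ∎

*Proof of Proposition 4.2.* Prongs become shorter as $L$ increases. Let $L_*$ be the first length at which $2n$ of the $4n$ prongs of zeros have length at most $\ell$.

Apply Lemma 5.1(a) with $\delta^2$ in place of $\delta$, and with $L$ uniform on $[1,2]$. Some rectangle has height at most $A$, so w.h.p. all prongs are shorter than $e^{C\delta^2n}$. Stretch horizontally by $e^{\delta n}/4$ and contract vertically by the same factor. This preserves the law of $(X,o)$, so $L_*\le e^{\delta n}/2$ w.h.p.

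Now apply Lemma 5.1(b) with $L$ uniform on $[L_*,L_*+1]$. At least half of the prongs have length at most $\ell$, so $m/(1-q)\le2\ell$ w.h.p. In particular, all but $o(n)$ rectangles have width at least $1/(\ell\log n)$. Hence only $o(n)$ prongs end on the last unit of $I$, and the number of prongs of length at most $\ell$ is $2n+o(n)$. It follows that $m/(1-q)=(1+o(1))\ell/\log2$, which gives (4.2). On the exceptional event, take any parameters satisfying (4.2) and an independent $X^*$. ∎

## 6. Proof of Proposition 4.3

### 6.1. The flow on a tree of rectangles

Define a simply connected surface $\mathcal S$ as follows. To a stub, attach a rectangle of exponential area. Place a zero at a uniform height on its far side. This fixes the offset and two indices of that zero. Its other two prongs, called *fresh*, receive independent indices with law $(p_i)$. Repeat at the three new stubs.

We use three kinds of root: a point of a given stub, a zero of random type, and a *typical point*. The last is a uniform point on a vertical segment of height $m(i+j+1)$, with $i,j$ independent of law $(p_i)$, from which we grow in both directions.

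**Lemma 6.1 (Coupling to a branching process).**

*(a) The zeros of $\mathcal S$ can be identified with individuals of a copy of $\mathcal B$, so that their steps are those of their geodesics from the root. Two copies are used if the root is a zero. Consequently, the expected number of zeros whose steps lie in a given set is at most its Lebesgue measure, or twice that for a root zero. The same holds for the expected area of such points.*

*(b) Take a typical point as root. Consider sequences of at most $\log n$ steps, of total length at most $\log n$, that satisfy the first two conditions for robustness with margin $2\theta$. Uniformly over these, the zeros whose geodesic is robust with margin $2\theta$ have intensity $1-o(1)$.*

*Proof.* (a) Let $\mathcal V_v$ be the set of points whose geodesic from the root has $v$ as its last zero. The directions in which a geodesic can leave $v$ fill an angle $2\pi$. The last step therefore embeds $\mathcal V_v$ in the plane, up to a null set. Different sets $\mathcal V_v$ are disjoint.

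Reveal $\mathcal S$ by moving vertical cross-sections away from the root at unit speed. Each zero adds a total height of bounded conditional mean, so this process does not explode. Zeros appear at rate one per unit of swept area. The geodesic to a point of a cross-section lies in the revealed part, so its last zero and last step are predictable.

The children of $v$ thus have compensator $\mathbf 1_{\mathcal V_v}\,dw$. Add independent Poisson points outside $\mathcal V_v$, each with an independent copy of $\mathcal B$ attached. A point process whose compensator is Lebesgue measure is Poisson (Watanabe's theorem; see [7]). Its multivariate form shows that the completed offspring processes are independent.

(b) By the compensation formula, the intensity is the success probability of the following experiment. Sweep along the prescribed path, insert zeros at its prescribed vertices, and let other zeros appear at rate one on the current cross-section.

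The top of the current rectangle changes only at a zero on or above the path, and the new top is the end of a fresh prong. The bottom behaves symmetrically. So the path stays at distance one from the boundary unless the root is within $2\log n$ of the boundary, or a zero within $2\log n$ of the path has a fresh prong shorter than $2\log n$. This has probability $O(\log^3n/\ell)$.

At each change of the top, its distance from the path is multiplied by an independent uniform variable, or by zero, and is increased by a fresh prong. Between changes it moves by at most $\log n$ in total. Heights therefore have exponential tails on the scale $\ell$. W.h.p. fewer than $\ell^2$ zeros are met, and all their prongs are shorter than $\ell\sqrt{\log n}$.

The remaining failures are a prong shorter than $2\theta$, a zero within $2\theta$ of the path, and an area outside $[\theta,\log^2n]$. Together they have probability $O(\theta\ell^2)=o(1)$. ∎

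### 6.2. A comparison of the flows on $X^*$ and on the tree

As in [4], we pair a stub only when the exploration reaches it. Each admissible type occurs $n^{1-o(1)}$ times, and $\sum_\tau(np_\tau-\lfloor np_\tau\rfloor)=n^{o(1)}$.

Suppose that at most $n^{1/10}$ zeros have been revealed, and pair a free stub whose indices are admissible. The result is within $n^{-9/10+o(1)}$, in total variation, of one step in the construction of $\mathcal S$. For each admissible type, the relative error is equally small. Any specified revealed stub is chosen with probability at most $n^{-1+o(1)}$.

An *excursion* is an admissible itinerary that starts at a free stub and runs through distinct unrevealed zeros. It is *closed* if its last rectangle ends at a zero already seen, and *open* otherwise. Its length is the distance along it from the initial stub to the last rectangle. From a given stub,
$$
\begin{aligned}
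\mathbb E\,\#\{\text{open excursions of length}\le s\}&\le\theta^{-5}e^{\lambda s},\\
\mathbb E\,\#\{\text{excursions of length}\le s\text{ closing at a given stub}\}&\le n^{-1+o(1)}e^{\lambda s},
\end{aligned}\tag{6.1}
$$
for $s\le\log n$. To see this, place $\ell^2$ evenly spaced points on the initial stub of $\mathcal S$. An admissible rectangle within distance $s$ of the stub has area at least $\theta^3$ within distance $s+2$ of one of these points. The first bound now follows from Lemma 6.1(a) and (2.2). The second follows by pairing one more stub.

For several excursions of total length at most $s$, these bounds multiply. The factor $e^{\lambda s}$ appears only once, and dividing up the length costs $C\log n$ per excursion.

### 6.3. Clusters from two points and their connection

We prove part (a). Weight the law of $X^*$ by the square of its area. This changes it by $o(1)$ in total variation, and makes the rectangles containing $x^*,y^*$ uniform, with size-biased areas.

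Put $r=t/20$. Reveal all rectangles reached from $x^*$ or $y^*$ by admissible curves of length at most $r$, together with their zeros. Call the revealed part $F$. By Section 6.2, w.h.p. $|F|\le n^{1/20+o(1)}$, and $F$ agrees with the corresponding parts of two independent trees $\mathcal S,\mathcal S'$. We work on this event.

A geodesic in $\Gamma(u)$ is *direct* if it consists of a path in the first cluster, one closed excursion, and a path in the second cluster. Any other geodesic contains two closed excursions. By (6.1), the probability that one exists is at most
$$
\bigl(|F|^2n^{-1+o(1)}\bigr)^2e^{\lambda t}=o(1).
$$

Fix a bounded box $J$ of marks. Let $\mu_F(J)$ be the expected number, given $F$, of direct geodesics with mark in $J$.

**Lemma 6.2 (The intensity of connections).** *Let $W,W'$ be the martingale limits associated with $\mathcal S,\mathcal S'$. Then $\mu_F(J)-WW'\Lambda(J)\to0$ in probability. The expected number of these geodesics that are not robust tends to zero.*

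*Proof.* The area of $X^*$ is $(2+o(1))n$. By Lemma 6.1(a) and (2.2), the direct geodesics with $k$ steps have length density at most
$$
\frac{1+o(1)}{2n}\cdot\frac{\lambda^{2k}s^{2k-1}}{(2k-1)!}.
$$
The central limit theorem for the Poisson distribution gives
$$
\mathbb E\mu_F(J)\le\Lambda(J)+o(1).\tag{6.2}
$$
The same density bound shows that the marks are tight.

For a matching lower bound, we cut each path at a *reversal*. This is a zero at which the horizontal direction changes. A reversal uses two stubs with no prong in common, and it always satisfies the angle condition.

Let $k_*=\lfloor\frac14\log n\rfloor$, and fix $j$. For $v\in\mathcal B$ and $v'\in\mathcal B'$, follow the steps of $v$ and then the steps of $v'$ backwards. Call the pair *linked* if $|v|\le k_*+j$ and the junction is the first reversal with index above $k_*$. Put
$$
\Psi_j=\frac1{2n}\#\{\text{linked pairs with mark in }J\}.
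$$

Condition on the first $i$ generations of both processes. By (2.2) and dominated convergence, the conditional mean of $\Psi_j$ tends to $(1-2^{-j})W^{(i)}W'^{(i)}\Lambda(J)$.

Consider the contribution of the descendants of two individuals $v_0,v_0'$ of generation $i$. By (2.3) and the $L^2$ bound on the martingale, its conditional $L^2$ norm is at most $Cj\,e^{-\lambda(T_{v_0}+T_{v_0'})}$. Two such contributions are independent unless they share $v_0$ or $v_0'$. The mean conditional variance is therefore at most $Cj^24^{-i}$. Letting $i\to\infty$ gives
$$
\Psi_j-(1-2^{-j})WW'\Lambda(J)\longrightarrow0\quad\text{in }L^1.\tag{6.3}
$$

Now keep only the pairs with the following properties:

- the joined sequence satisfies the first two conditions for robustness with margin $2\theta$;
- $v,v'$ are zeros of $\mathcal S,\mathcal S'$ whose geodesics are robust with margin $2\theta$;
- the first coordinate of the mark is at least $\theta$ from the sides of $J$;
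- $T_v,T_{v'}\ge t/4$, and neither zero belongs to $F$.

Call the resulting sum $\Psi_j'$. By Lemma 6.1(b) and (2.2), these restrictions remove an expectation $o(1)$, apart possibly from the exclusion of $F$. That exclusion costs at most $C\,\mathbb E|F|\,e^{-\lambda t/4}=o(1)$.

Let $P_d$ be the probability that a stub has size $d$, so that $p_ip_j/P_d=1/d$ when $i+j+1=d$. Take two free stubs of sizes $d,d'$ that face the same way. They are joined to opposite stubs of a single zero, with prescribed admissible indices, with probability
$$
(1+o(1))\frac{2np_\tau}{(2nP_d)(2nP_{d'})}=\frac{1+o(1)}{2n}\cdot\frac1d\cdot\frac1{d'}.
$$
This is $1/(2n)$ times the corresponding probability in two independent trees. The only difference is that the common zero has one offset instead of two. Replacing the offset of $v'$ by that of $v$ moves it by at most $m$, which our margins absorb.

It follows that the robust geodesics alone contribute at least $(1-o(1))\mathbb E[\Psi_j'\mid F]$ to $\mu_F(J)$. For every fixed $s$, Lemma 6.1(b) shows that w.h.p. $F$ determines all individuals with $T_v\le s$. Hence $\mathbb E[WW'\mid F]-WW'\to0$ in $L^1$. Let $j\to\infty$ in (6.3). The lower bound then has the same limiting mean as (6.2), which proves both assertions. ∎

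It remains to prove the Poisson limit. Condition on $F$ and on a fixed number of direct geodesics with disjoint excursions. Suppose that another direct geodesic meets one of these excursions.

If it makes two closed excursions from the revealed set, the earlier bound applies. Otherwise it makes exactly one, which has an end on one of the given excursions and has length at most $t-2r$. By (6.1), this has probability at most
$$
|F|\,n^{-1+o(1)}e^{\lambda(t-2r)}=n^{-1/20+o(1)}.\tag{6.4}
$$
The same quantity bounds the contribution of any one free stub to $\mu_F$.

By Section 6.2, the expected number of ordered tuples of direct geodesics with disjoint excursions and marks in $J_1,\ldots,J_k$ is therefore $\prod_i\mu_F(J_i)+o(1)$.

Let $\mathcal O$ be the event that the excursions of some two direct geodesics meet. Apply (6.4) with $k$ and with $k+1$ given geodesics. This shows that $\mathcal O$ has probability $o(1)$, even when conditioned on such a tuple. The factorial moments of the counts, restricted to $\mathcal O^c$, are thus asymptotically those of a Poisson process with intensity $\mu_F$. Together with Lemma 6.2, this proves (a).

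### 6.4. Avoiding a small set

For (b), let $K_e$ be the number of self-avoiding admissible itineraries that contain $e$ and carry a curve of length at most $t$. By (6.1), the expected total number of such itineraries is at most $\theta^{-C}n^2$.

Reveal one of them. Any other that meets it consists of pieces of the first, at most two open excursions, and some closed excursions. Each closed excursion costs a factor $n^{-1+o(1)}$, so the expected number of these others is at most $\theta^{-C}n$. Hence
$$
\mathbb E\sum_eK_e^2\le\theta^{-C}n^3.
$$
Direct geodesics are self-avoiding, and admissible areas are at most $\log^2n$. By the Cauchy–Schwarz inequality, the probability in (b) is at most
$$
o(1)+Cn^{-2}\log^4n\;\mathbb E\sum_{e\in\mathcal D}K_e\le o(1)+\theta^{-C}\sqrt\eta=o(1).
$$

For (c), explore from a uniform zero along admissible curves of length $2\rho+3$, and couple with $\mathcal S$. Suppose that a curve of length $\rho+1$ reaches the boundary of $\mathcal S$. As in the proof of Lemma 6.1(b), some zero within distance $2\rho+2$ then has a fresh prong of length at most $\rho+1$. Here all prongs of the root count as fresh.

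By Lemma 6.1(a), except with probability $Ce^{3\lambda\rho}/\ell$, this does not happen and the exploration reaches at most $\ell$ zeros within distance $2\rho+3$. Call the root *quiet* in that case. W.h.p. all but $o(n\ell^{-1/2})$ zeros are quiet.

W.h.p. at most $C\theta n$ rectangles are inadmissible or in $\mathcal D$. The stubs of admissible rectangles at their zeros can be covered by $C\theta n\ell^2$ unit intervals. A quiet zero that is not safe is either an end of one of these rectangles, or within admissible distance $\rho+1$ of one of the intervals. By quietness, each interval accounts for at most $\ell$ such zeros. Their number is thus at most $C\theta\ell^3n$, which proves (c). ∎

## 7. Proof of Proposition 4.4

Let the root $z$ be either a regular point, counted with area measure, or a zero, counted with counting measure. Let $y_1,\ldots,y_j$, with $j\le4$, be regular points counted with area measure. Choose shortest paths from $z$ to these points whose union is a tree $\mathcal T$. Its edges are straight segments. Its *shape* is the rooted tree, with the labels of the zeros forgotten.

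**Lemma 7.1 (Density of shortest-path trees).** *For a shape containing $k$ zeros, the expected measure of the tuples $(z,y_1,\ldots,y_j)$ whose tree has edge vectors in $dw$ is at most*
$$
Cn\,(k+2)^Ce^{Ck^2/n}\,dw.
$$

*Proof.* We contract the tree to its root and count the resulting surfaces.

*The contraction.* A zero of order $a$ can be moved by a small vector $v$. One slits its $a+1$ outgoing segments with vector $v$ and reglues them cyclically. This preserves the area and changes only the periods relative to that zero. Moving by $-v$ undoes it. Such motions can be continued until a saddle connection shrinks to a point.

Let $r$ decrease to zero, and call the points of $\mathcal T$ at depth $r$ its *tips*. Initially the tips are the marked points $y_i$, each starting when $r$ reaches its depth. Move every tip towards $z$ along its edge at unit speed. When tips reach a vertex, they merge with it, and the merged zero becomes a tip.

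The slits made between depths $r$ and $r-\varepsilon$ lie outside the open ball $B(z,r-\varepsilon)$. By induction, at stage $r$ the ball $B(z,r)$ and the remaining tree are unchanged, and every tip is at distance exactly $r$ from $z$.

For almost all data, there are no other collisions. Such a collision would put a nonzero integer combination of the remaining period coordinates on a polygonal line determined by $w$, or would give two distinct tips the same displacement from $z$. Both are null events.

*Ordinary merges.* Suppose that a tip reaches a simple zero $\sigma\ne z$ with one child, along an edge with vector $w_e$. Besides this edge, $\sigma$ has exactly one ray in the direction $w_e$. By the angle condition, that ray almost surely makes an angle less than $\pi$ with the parent edge.

This ray cannot be a second saddle connection of vector $w_e$ to the tip, since cutting the corner would bring the tip closer than $r$ to $z$. So only the edge itself shrinks. To undo the merge, one needs only to know which ray of the merged zero is this other ray. It is the unique ray in the direction $w_e$ within an angle $\pi$ of the parent edge. An ordinary merge can therefore be undone in just one way.

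*The other merges.* There are at most eight merges at branch points or at the root. Perform them one at a time, during the last $\varepsilon$ of the motion. This works for almost all data once $\varepsilon$ is small, and our bounds do not depend on $\varepsilon$.

Here several homologous saddle connections may shrink together. We use the description in [9]. If two zeros of total order $a$ collide along $p$ such connections, the surface splits into $p$ closed surfaces. These have distinguished zeros of orders $\kappa_i\ge0$, with $\sum_i(\kappa_i+2)=a+2$. The collision is undone by specifying the vector, the cyclic order of the pieces, and, for each piece, a decomposition $\kappa_i=\kappa_i'+\kappa_i''$ and one of $\kappa_i+1$ rays.

*Counting.* The contraction ends with surfaces $Y_i\in\mathcal H(\kappa_i,1^{n_i})$ for $0\le i\le p$, where
$$
\sum_i(\kappa_i+2)=k+2,\qquad\sum_in_i=N:=n-k.
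$$
Given these surfaces, the labels and $w$, there are at most $(k+2)^C\prod_i(\kappa_i+1)^2$ preimages. The total area is preserved. The edges of $\mathcal T$, together with bases of the relative homology of the $Y_i$, form an integral basis of the relative homology of the marked surface $X$. So the contraction locally preserves Lebesgue measure in period coordinates.

By (2.1), the density is at most
$$
(k+2)^C\,\frac{2^k}{(2n)!}\sum_{p,(\kappa_i),(n_i)}\frac{n!}{\prod_in_i!}\prod_{i=0}^pC(\kappa_i+1)\,(2n_i+\kappa_i+1)!.
$$
Use $(2n_i+\kappa_i+1)!\le(2n_i)!\,(2n+1)^{\kappa_i+1}$, together with
$$
\sum_{(n_i)}\frac{N!}{\prod_in_i!}\prod_i(2n_i)!\le(2N)!\sum_{(n_i)}\binom N{n_0,\ldots,n_p}^{-1}\le3^p(2N)!
$$
and $\sum_{(\kappa_i)}\prod_i(\kappa_i+1)=\binom{k+1}{2p+1}$. The density is then at most
$$
Cn(k+2)^C\prod_{i=1}^k\frac{2n+1}{2n+1-2i}\;\sum_{p\ge0}\binom{k+1}{2p+1}\Bigl(\frac Cn\Bigr)^p.
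$$
The product is at most $e^{Ck^2/n}$, and the sum is at most $(k+1)e^{Ck^2/n}$. ∎

*Proof of Proposition 4.4.* For (a), take a zero as root and $j=4$. There are at most $(k+2)^C$ shapes with $k$ zeros. Each has $k+3$ edges, of total length at most $4s$. By Lemma 7.1 and (2.2),
$$
\mathbb E\sum_\sigma|B(\sigma,s)|^4\le Cn\sum_{k\le n}(k+2)^Ce^{Ck^2/n}\frac{(4\lambda s)^{2k+6}}{(2k+6)!}\le n(\log n)^Ce^{4\lambda s}.
$$
In the last step, $e^{Ck^2/n}$ is bounded for $k\le\sqrt n$. The remaining terms are negligible, because $e^{Ck^2/n}\le e^{Ck}$ and $s\le\log n$.

For (b), take a regular root and $j=1$. The event $A<n$ has exponentially small probability. Outside it, the probability in (b) is at most
$$
\frac Cn\sum_{k\le n}(k+2)^Ce^{Ck^2/n}\int_\rho^t r\,\frac{(\lambda(t-r))^{2k}}{(2k)!}\,dr\le(\log n)^Ce^{-\lambda\rho}.\qquad∎
$$
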